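\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}{Corollary}[thmx]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ve}{\varepsilon}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Non-positively curved manifolds with non-residually finite fundamental group via conformal deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\geq5$ we construct a closed smooth Riemannian manifold of non-positive sectional curvature whose fundamental group is not residually finite. The examples have rank one, and each contains a closed geodesic that no finite cover can unwrap. We make a three-manifold modelled on $\HH^2\times\R$ cross itself along a flat torus and thicken it to dimension five. Its normal bundle is then forced to be curved, and a conformal deformation of the type used in \cite{JPR} removes the positive sectional curvature that this may cause. The resulting manifold is closed up by Ontaneda's Riemannian hyperbolization.
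\end{abstract}

\tableofcontents

\section{Introduction}

Let $(N,g)$ be a closed Riemannian manifold with sectional curvature $K\leq0$. A long-standing question asks whether every closed geodesic of $N$ can be unwrapped in some finite cover or, equivalently, whether $N$ has finite covers of arbitrarily large injectivity radius. In algebraic terms, one asks whether $\pi_1(N)$ is \textit{residually finite}, which means that each non-trivial element survives in some finite quotient. For $K<0$ this is a special case of Gromov's question on hyperbolic groups \cite{Gromov}.

The answer is positive for the main families of examples. Locally symmetric manifolds have linear fundamental groups, and these are residually finite by Malcev's theorem \cite{Malcev}. In dimension at most three the answer is always positive, by Hempel's theorem \cite{Hempel} and geometrization. More recently, Lafont and Ruffoni \cite{LR} proved that strict hyperbolization, including Ontaneda's Riemannian version of it \cite{Ontaneda}, produces virtually special and hence residually finite groups.

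For singular metrics the answer is negative. Wise \cite{Wise} found a compact non-positively curved $2$-complex whose fundamental group
\begin{equation}\label{wise}
\langle a,b,s,t \mid ab=ba,\ sas^{-1}=(ab)^2,\ tbt^{-1}=(ab)^2\rangle
\end{equation}
is not residually finite, and Burger and Mozes \cite{BM} found such complexes with infinite simple fundamental group. Relative hyperbolization \cite{Hu} places examples of this kind inside closed manifolds with locally CAT(0) polyhedral metrics. Earlier, Mess \cite{Mess} had constructed closed aspherical manifolds whose groups are not residually finite. None of these constructions gives a Riemannian metric with $K\leq 0$, and there is no general way to obtain one. Some locally CAT(0) manifolds carry no such metric \cite{DJL}, and the groups of some non-positively curved $2$-complexes fix a point whenever they act isometrically on a Hadamard manifold \cite{IN}. To our knowledge, the Riemannian question has remained open.

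We answer it with a technique from the study of geodesic flows. Following Carneiro and Pujals \cite{CP}, de Jesus, Pi\~neyr\'ua and Roma\~na \cite{JPR} deform a locally symmetric metric in a thin tube around a closed geodesic. They multiply the metric by $e^h$, where $h$ and $dh$ vanish on the geodesic. The geodesic and its parallel transport are unchanged, while the transversal Hessian of $h$ moves the curvature by a definite amount. They use this to raise one curvature to zero. We use it with the opposite sign, along a totally geodesic three-manifold that contains many flat planes. These planes have to stay flat, so the curvature must be controlled to second order around them. This gives the following result.

\begin{thmx}\label{thmA}
There are an orientable Riemannian $5$-manifold $(W,\til g)$, not complete, and a compact connected polyhedron $Z\subset W$ such that
\begin{enumerate}
\item $\pi_1(Z)$ is not residually finite;
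\item $\til K\leq0$ on $W$, and $\til K<0$ on $W\setminus Z$.
\end{enumerate}
\end{thmx}

The set $Z$ is not locally convex, and neither are its thin neighborhoods. However, it has neighborhoods whose boundary is concave in at most one direction. Since the curvature is negative there, one can attach a collar that makes the boundary convex, and then use Ontaneda's work to obtain a closed manifold. This leads to our main result.

\begin{thmx}\label{thmB}
For every $n\geq5$ there is a closed $C^\infty$ Riemannian $n$-manifold $N$ with $K\leq0$ and of rank one such that $\pi_1(N)$ is not residually finite.
\end{thmx}

Two consequences are immediate, one geometric and one algebraic.

\begin{corox}\label{corB1}
The manifold $N$ has a closed geodesic all of whose lifts to all finite covers are closed of the same length. There is a constant that bounds the injectivity radius at every point of every finite cover of $N$.
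\end{corox}

\begin{corox}\label{corB2}
Some non-trivial element of $\pi_1(N)$ lies in the kernel of every finite-dimensional linear representation, over every field.
\end{corox}

Dimension four is the only one left undecided. Our manifolds contain flat tori, so they say nothing about the case $K<0$. The algebraic reason for the failure of residual finiteness is the one at work in Wise's group \eqref{wise}. What is new is its realization by a smooth metric.

Section \ref{prelim} collects curvature formulas and the results that we quote. In Section \ref{breaking} we build $Z$ from an explicit model and examine its fundamental group. Section \ref{curv} estimates the curvature, first for the model and then for the deformed metric, and proves Theorem \ref{thmA}. Theorem \ref{thmB} and its corollaries are proved in Section \ref{closing}.

\section{Preliminaries}\label{prelim}

All metrics are $C^\infty$. We write $R(U,U')=g(R(U,U')U',U)$ for the numerator of the sectional curvature, and $\tr_\sigma$ for the trace of a symmetric form on a $2$-plane $\sigma$. Second fundamental forms are signed so that Euclidean balls have $\II>0$.

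\subsection{Riemannian geometry}

If $U$ and $U'$ are constant vector fields in a chart with Christoffel map $\Gamma$, then
\begin{equation}\label{coord}
\begin{split}
R(U,U')={}&-\tfrac12\left(\partial_{U'}^2g(U,U)-2\partial_U\partial_{U'}g(U,U')+\partial_U^2g(U',U')\right)\\
&+|\Gamma(U,U')|^2-g(\Gamma(U,U),\Gamma(U',U')).
\end{split}
\end{equation}
The curvature of a conformal metric $\til g=e^{2u}g$ is given by
\begin{equation}\label{conf}
e^{2u}\til K(\sigma)=K(\sigma)-\tr_\sigma\Hess u-|du|^2+\big|du|_\sigma\big|^2.
\end{equation}
For a metric $dt^2+h_t$, put $\II_t=\frac12\partial_th_t$ and let $R^t$ be the curvature of $h_t$. Every plane has a basis $X$, $U=\cos\theta\,Y+\sin\theta\,\partial_t$ with $X,Y$ tangent to a slice. The equations of Gauss, Codazzi and Riccati give
\begin{equation}\label{gauss}
\begin{split}
R(X,U)={}&\cos^2\theta\left(R^t(X,Y)-\det\nolimits_{X,Y}\II_t\right)+\sin^2\theta\,(\II_t^2-\partial_t\II_t)(X,X)\\
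&+2\sin\theta\cos\theta\left((\nabla_X\II_t)(Y,X)-(\nabla_Y\II_t)(X,X)\right),
\end{split}
\end{equation}
where $\det_{X,Y}\II=\II(X,X)\II(Y,Y)-\II(X,Y)^2$.

We use two standard facts about $K\leq0$. The distance to a totally geodesic submanifold is convex near that submanifold. A compact connected locally convex subset of a closed manifold is $\pi_1$-injective \cite[II.4.14]{BH}.

\subsection{Conformal deformation along a submanifold}

Let $P$ be a component of the fixed set of an isometric involution, so that $P$ is totally geodesic. Let $\rho$ be the distance to $P$, put $\varphi=\rho^2/2$, and let $H$ be the Hessian of $\varphi$, viewed as an endomorphism. Along $P$ it is the orthogonal projection onto the normal bundle. For a plane $\sigma$ near $P$ with orthonormal basis $e_1,e_2$, define its \textit{tilt} $s=s(\sigma)\geq0$ by
\[
s^2=|He_1|^2+|He_2|^2 .
\]
In the next two lemmas we work near a compact subset of $P$. The symbol $o(\cdot)$ refers to $\rho\to0$, uniformly in $\sigma$.

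\begin{lemma}\label{tilt}
There is a constant $C$ such that, for small $\rho$:
\begin{enumerate}
\item $\big|d\varphi|_\sigma\big|\leq\rho s$;
\item $\tr_\sigma H\geq s^2-C\rho^2$;
\item if $K\leq0$ near $P$, then $\tr_\sigma H\geq(1-C\rho^2)s^2$;
\item if the metric induced on $P$ is non-positively curved, then $K(\sigma)\leq C(\rho^2+s^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $|\nabla\varphi|^2=2\varphi$ gives $H\nabla\varphi=\nabla\varphi$. Hence $d\varphi(e_k)=g(\nabla\varphi,He_k)$, which proves 1. The remaining eigenvalues of $H$ are $\rho$ times the principal curvatures of the tube of radius $\rho$. As $P$ is totally geodesic, each of them is $O(\rho^2)$ or $1+O(\rho^2)$. So $H-H^2=O(\rho^2)$, which proves 2. If $K\leq0$, then also $H\geq0$, and 3 follows.

For 4, regard $K$ as a function on the Grassmann bundle of $2$-planes. It is invariant under the involution, and the planes tangent to $P$ form a component $\mathcal G$ of the fixed set. Thus the derivative of $K$ normal to $\mathcal G$ vanishes. Moreover $K\leq0$ on $\mathcal G$, and the squared distance from $\sigma$ to $\mathcal G$ is $O(\rho^2+s^2)$. Taylor's formula gives 4.
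\end{proof}

\begin{lemma}\label{deform}
Let $\chi$ be a smooth function, $u=\chi\varphi$ and $\til g=e^{2u}g$. Then $P$ is totally geodesic for $\til g$, with the same induced metric, and
\[
e^{2u}\til K(\sigma)\leq K(\sigma)-\chi\tr_\sigma H-\chi^2\rho^2+2|d\chi|\rho s+\|\Hess\chi\|\rho^2+o(\rho^2+s^2).
\]
\end{lemma}

\begin{proof}
The first claim holds because $u$ and $du$ vanish on $P$. We have
\[
\Hess u=\chi H+d\chi\otimes d\varphi+d\varphi\otimes d\chi+\varphi\Hess\chi,\qquad |du|^2=\chi^2\rho^2+O(\rho^3).
\]
By item 1 of Lemma \ref{tilt}, the two mixed terms have trace at most $2|d\chi|\rho s$ in absolute value, and $\big|du|_\sigma\big|^2\leq2\chi^2\rho^2s^2+O(\rho^4)$. Substitute in \eqref{conf}.
\end{proof}

\subsection{Riemannian hyperbolization}

The following is the one deep result that we quote. It is not needed for Theorem \ref{thmA}.

\begin{theorem}[Ontaneda \cite{Ontaneda}]\label{ont}
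Let $(B,h)$ be a closed connected orientable Riemannian $4$-manifold. For arbitrarily large $t_1$ there is a compact Riemannian $5$-manifold with $K<0$ whose boundary consists of two copies of $B$, each with a collar isometric to
\[
\left([t_1,t_1+1)\times B,\ dt^2+e^{2t}h\right).
\]
\end{theorem}

This manifold is the smoothed hyperbolization of the suspension of $B$, with neighborhoods of the two cone points removed. It is constructed in the proof of Ontaneda's Theorem A, before the cusps are attached; see Sections 8.5 and 11 of the long version of \cite{Ontaneda}. The construction applies to general $B$, under a condition on $h$-cobordisms that is needed only when $\dim B\geq5$; see \cite[Section 1]{Bel}. Nguyen Phan used it to close up non-positively curved manifolds with warped ends, as we shall do, and obtained the next statement.

\begin{theorem}[Nguyen Phan \cite{NP}]\label{np}
Every closed Riemannian $n$-manifold with $K\leq0$ embeds as a totally geodesic submanifold of a closed Riemannian $(n+1)$-manifold with $K\leq0$ and of rank one.
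\end{theorem}

\section{Breaking residual finiteness}\label{breaking}

\subsection{The model}

Choose $a,b\in\R^2$ such that, with $c=a+b$,
\[
|a|=|b|=2\ell,\qquad |c|=\ell .
\]
Then $\langle a,b\rangle=-7\ell^2/2$. The directions of $a,b,c$ are fixed, and the scale $\ell>0$ will be chosen later. Let $x_1,x_2,x_3$ be unit covectors vanishing on $a,b,c$ respectively. They are pairwise independent.

Let $z_1,z_2,z_3$ be the spatial coordinates on the hyperboloid model of $\HH^3$. They satisfy
\begin{equation}\label{hyp}
\Hess z_i=z_i\,g_{\HH^3},\qquad \langle\nabla z_i,\nabla z_j\rangle=\delta_{ij}+z_iz_j .
\end{equation}
The \textit{model} is $\HH^3\times\R^2$ with the metric
\begin{equation}\label{model}
g_0=g_{\HH^3}+G_z,\qquad G_z=g_{\R^2}+\sum_{i=1}^3z_i^2\,x_i\otimes x_i .
\end{equation}
It does not depend on $\ell$. Translations of $\R^2$ and sign changes of the $z_i$ are isometries. Hence the \textit{sheets}
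\[
S_i=\{z_j=0\text{ for all }j\neq i\}
\]
are totally geodesic. Put $z_i=\sinh r$ and complete $x_i$ to Euclidean coordinates $(x_i,y_i)$ on $\R^2$. The metric of $S_i$ becomes
\begin{equation}\label{sheet}
dr^2+\cosh^2r\,dx_i^2+dy_i^2 .
\end{equation}
So the sheets are three copies of $\HH^2\times\R$ that meet along the flat plane $z=0$. Their Euclidean factors point along $a$, $b$ and $c$.

Let $\Lambda=\Z a+\Z b$. Let $\epsilon:\Lambda\to\{\pm1\}$ be the character with $\epsilon(a)=-1$ and $\epsilon(b)=1$, and put $\Lambda_0=\ker\epsilon$. Note that $c\notin\Lambda_0$. The group $\Lambda$ acts freely on the model, by the orientation preserving isometries
\[
\lambda\cdot(z_1,z_2,z_3,p)=(z_1,\epsilon(\lambda)z_2,\epsilon(\lambda)z_3,p+\lambda).
\]
In the quotient, $z=0$ becomes a flat torus $T=\R^2/\Lambda$. The rest of the sheets becomes four \textit{half-sheets} of the form $\{r>0\}\times\R^2/\Lambda'$.

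By \eqref{sheet}, each half-sheet is a flat circle bundle over a hyperbolic half-cylinder. If $(f,f')$ is a basis of $\Lambda'$ with $f$ the class of the fiber, the holonomy of this bundle is a rotation by the fraction $\langle f,f'\rangle/|f|^2$ of a turn. We call this fraction the \textit{twist}. It is defined modulo $1$ and up to sign. The data are as follows:
\[
\begin{array}{c|c|c|c}
\text{half-sheet}&\Lambda'&(f,f')&\text{twist}\\ \hline
z_1>0&\Lambda&(a,b)&1/8\\
z_1<0&\Lambda&(a,b)&1/8\\
z_2\neq0&\Lambda_0&(b,2a)&1/4\\
z_3\neq0&\Lambda_0&(2c,b)&1/4
\end{array}
\]
In all four cases the fiber has length $2\ell$. The closed geodesic bounding the base has length $\mathrm{area}(\R^2/\Lambda')/2\ell$, which is a fixed multiple of $\ell$.

\subsection{The polyhedron and its fundamental group}

Let $L\geq3$ be a number, to be fixed in Section \ref{deformed} in terms of the model alone. Let $\Sigma$ be a hyperbolic four-holed sphere with geodesic boundary components of the four lengths just found. By the collar lemma \cite[Chapter 4]{Buser}, we can choose $\ell$ so small that they have disjoint collars of width $L+1$.

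Let $P\to\Sigma$ be the flat circle bundle with fibers of length $2\ell$ whose holonomies around the boundary components are the rotations by $\frac18,-\frac18,\frac14,-\frac14$ of a turn. It exists because these numbers add up to zero. It is locally isometric to $\HH^2\times\R$. Its fundamental group is $\Pi=F_3\times\langle f\rangle$, where $F_3$ is free of rank three and $f$ is the fiber.

The four boundary collars of $P$ are isometric to the parts $r<L+1$ of the four half-sheets. Fix such isometries. They define covering maps from the boundary tori of $P$ to $T$, of degrees $1,1,2,2$. Use these maps to form
\[
Z=T\cup_{\partial P}P .
\]

\begin{proposition}\label{notRF}
The group $\pi_1(Z)$ is not residually finite.
\end{proposition}

\begin{proof}
We write groups multiplicatively. The group $\pi_1(Z)$ is the fundamental group of a graph of groups with vertex groups $\Lambda$ and $\Pi$ and four edges, whose groups inject into both. Take the last edge as a maximal tree. Then $\Lambda*_{\Lambda_0}\Pi$ is a subgroup of $\pi_1(Z)$, and $c^2=f^{\pm1}$. The other edges show that $a$ and $b$ are each conjugate to $f$ or to $f^{-1}$.

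Choose $d\in\Pi\setminus\Lambda_0$. Since $c\in\Lambda\setminus\Lambda_0$, the word $cdc^{-1}d^{-1}$ is reduced in the amalgam. So it is a non-trivial element.

Consider a finite quotient, and denote images by the same letters. The elements $a$, $b$ and $c^2$ have the same order $k$. As $a$ and $b$ commute, $c^k=a^kb^k=1$. Thus the order of $c$ is at most that of $c^2$, and so $\langle c\rangle=\langle c^2\rangle=\langle f\rangle$. Since $f$ commutes with $d$, the image of $cdc^{-1}d^{-1}$ is trivial.
\end{proof}

\subsection{The initial metric}\label{initial}

In the quotient of the model, the two remaining coordinates $z_j$ identify a neighborhood of each half-sheet with a neighborhood of the zero section in a flat plane bundle. For the last two half-sheets this bundle has trivial holonomy. For the first two it has holonomy $\epsilon(\lambda)\,\mathrm{Id}$. It is still trivial as a vector bundle, with fiber coordinate
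\[
\zeta=e^{i\pi\alpha(p)}(z_2+iz_3),
\]
where $\alpha$ is the linear form with $\alpha(a)=1$ and $\alpha(b)=0$.

Using these trivializations, glue a thin neighborhood of $T\cup\{r<L+1\}$ in the quotient of the model to a thin neighborhood of the zero section in $(P\setminus\{r\leq L\})\times\R^2$. We obtain a $5$-manifold $W\supset Z$, which we are free to shrink around $Z$. After reflecting some of the trivializations, $W$ is orientable.

With a cut-off function of $r$, interpolate between $g_0$ and the product metric of $P\times\R^2$. The resulting metric $g$ on $W$ has three properties:
\begin{itemize}
\item it equals $g_0$ near $T\cup\{r\leq L\}$;
\item it induces the given metric on $P$;
\item near $Z\setminus T$ it is invariant under the fiberwise involution $\zeta\mapsto-\zeta$.
\end{itemize}
We make no claim about the sign of its curvature where $r>L$.

\section{The new metric is non-positively curved}\label{curv}

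\subsection{Curvature of the model}

Take tangent vectors $U=\xi+X$ and $U'=\eta+Y$, with $\xi,\eta\in T\HH^3$ and $X,Y\in\R^2$. Write $\xi_i=dz_i(\xi)$ and $X_i=x_i(X)$, and likewise for $\eta$ and $Y$. Put
\[
\beta_i=X_i\eta-Y_i\xi,\qquad m_i=dz_i(\beta_i),\qquad t_{ij}=X_iY_j-X_jY_i,\qquad n_{ij}=\xi_i\eta_j-\xi_j\eta_i .
\]
Expanding both sides shows that
\begin{equation}\label{plucker}
t_{ij}n_{ij}=m_im_j-dz_j(\beta_i)\,dz_i(\beta_j).
\end{equation}
Let $x_i^\sharp$ be the vector dual to $x_i$ with respect to $G_z$, and set
\[
\gamma_{ij}=G_z(x_i^\sharp,x_j^\sharp),\qquad w_i=|\nabla z_i|=\sqrt{1+z_i^2}.
\]

\begin{lemma}\label{formula}
The curvature of $g_0$ is
\begin{equation}\label{R}
R(U,U')=-Q_0-\sum_im_i^2+\Big|\sum_iz_im_ix_i^\sharp\Big|^2-4\sum_{i<j}z_iz_j\gamma_{ij}t_{ij}n_{ij},
\end{equation}
where
\[
Q_0=|\xi\wedge\eta|^2+\sum_iz_i^2|\beta_i|^2+\sum_{i<j}z_i^2z_j^2t_{ij}^2 .
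\]
\end{lemma}

\begin{proof}
Apply \eqref{coord} with normal coordinates on $\HH^3$ and linear coordinates on $\R^2$. By \eqref{hyp}, $\Hess(z_i^2)=2dz_i^2+2z_i^2g_{\HH^3}$. So the second derivatives contribute
\[
-|\xi\wedge\eta|^2-\sum_i\left(m_i^2+z_i^2|\beta_i|^2\right).
\]
With $A_\xi Y=\sum_iz_i\xi_iY_ix_i^\sharp$, the Christoffel map is
\[
\Gamma(U,U')=A_\xi Y+A_\eta X-\sum_iz_iX_iY_i\nabla z_i .
\]
Its $\HH^3$-component contributes
\[
\sum_{i,j}z_iz_j(\delta_{ij}+z_iz_j)(X_iY_iX_jY_j-X_i^2Y_j^2)=-\sum_{i<j}z_i^2z_j^2t_{ij}^2 .
\]
Its $\R^2$-component contributes $|A_\xi Y+A_\eta X|^2-4\langle A_\xi X,A_\eta Y\rangle$, which equals
\[
|A_\eta X-A_\xi Y|^2+4\left(\langle A_\eta X,A_\xi Y\rangle-\langle A_\xi X,A_\eta Y\rangle\right).
\]
These are the last two terms of \eqref{R}.
\end{proof}

The last term of \eqref{R} has no sign, and it is present because $a,b,c$ are not mutually orthogonal. We absorb it with the help of \eqref{plucker}. Put $Q=Q_0+\sum_im_i^2/w_i^2$.

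\begin{lemma}\label{modelnpc}
There are $c_0>0$ and a neighborhood $\mathcal U\subset\HH^3$ of the three coordinate axes such that $R(U,U')\leq-c_0Q$ on $\mathcal U\times\R^2$. On this set $K\leq0$, and $K<0$ outside the sheets.
\end{lemma}

\begin{proof}
Let $k_{ij}=|\gamma_{ij}|w_iw_j$ for $i\neq j$. We first check that there is $k<1$ with $k_{ij}\leq k$ on the axes. Consider the first axis, and let $(e,e')$ be a Euclidean orthonormal basis with $x_1(e)=0$. On this axis
\[
\gamma_{ij}=x_i(e)x_j(e)+w_1^{-2}x_i(e')x_j(e'),\qquad w_2=w_3=1 .
\]
So $k_{1j}\leq|\langle x_1,x_j\rangle|<1$. The number $\gamma_{23}$ lies between $\langle x_2,x_3\rangle$ and $x_2(e)x_3(e)$. Both have absolute value less than $1$, because $x_2$ and $x_3$ are independent unit covectors. The other axes are treated in the same way.

Split each summand of the last term of \eqref{R} into two equal halves, and apply \eqref{plucker} to the second half. Since $|\gamma_{ij}|\leq1$, we get
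\begin{align*}
4|z_iz_j\gamma_{ij}t_{ij}n_{ij}|\leq{}&k_{ij}\left(z_i^2z_j^2t_{ij}^2+\frac{n_{ij}^2}{w_i^2w_j^2}+z_i^2\frac{dz_j(\beta_i)^2}{w_j^2}+z_j^2\frac{dz_i(\beta_j)^2}{w_i^2}\right)\\
&+|z_iz_j|(m_i^2+m_j^2).
\end{align*}
On the axes the covectors $dz_i/w_i$ are orthonormal. Hence, close enough to the axes, the sum over $i<j$ of the first line is at most $\frac{1+k}2Q_0$.

What is left of \eqref{R} is the quadratic form in $(m_1,m_2,m_3)$ given by
\[
-\sum_im_i^2+\Big|\sum_iz_im_ix_i^\sharp\Big|^2+\sum_{i<j}|z_iz_j|(m_i^2+m_j^2).
\]
On the axes it equals $-\sum_im_i^2/w_i^2$. So it is at most $-\frac12\sum_im_i^2/w_i^2$ near them. This proves the inequality with $c_0=(1-k)/2$.

Outside the sheets two coordinates $z_i,z_j$ are non-zero. As $x_i,x_j$ are independent, $Q=0$ then forces $\xi\wedge\eta$, $X\otimes\eta-Y\otimes\xi$ and $X\wedge Y$ to vanish. These are the three components of $U\wedge U'$. Thus $Q>0$ whenever $U$ and $U'$ span a plane.
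\end{proof}

To turn on the conformal factor we need a margin that does not deteriorate along a sheet.

\begin{lemma}\label{margin}
There is $c_1\in(0,1]$ such that, on a neighborhood of $S_i\cap\{|r|\geq1\}$,
\[
K(\sigma)\leq-c_1(\rho^2+s^2),
\]
where $\rho$ and $s$ are the distance and the tilt relative to $S_i$.
\end{lemma}

\begin{proof}
Take $i=1$ and $j\in\{2,3\}$, and assume $|z_1|\geq1$ and $|z_2|,|z_3|\leq1$. In this proof $C$ denotes constants that depend only on $x_1,x_2,x_3$. As quadratic forms on $\R^2$,
\begin{equation}\label{Gbound}
G_z\leq C(z_1^2x_1^2+x_j^2).
\end{equation}
Let $U,U'$ be an orthonormal basis of $\sigma$. By \eqref{Gbound},
\begin{align*}
1&=|\xi\wedge\eta|^2+|X\otimes\eta-Y\otimes\xi|^2+|X\wedge Y|^2\\
&\leq|\xi\wedge\eta|^2+C\left(z_1^2|\beta_1|^2+|\beta_j|^2+z_1^2t_{1j}^2\right).
\end{align*}
Multiplying by $z_j^2$ gives $z_j^2\leq CQ$. Since $\sinh^2\rho=z_2^2+z_3^2$, we obtain $\rho^2\leq CQ$.

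The vector $V_j=\eta_jX-\xi_jY$ satisfies $x_1(V_j)=dz_j(\beta_1)$ and $x_j(V_j)=m_j$. Using \eqref{Gbound} again,
\[
\xi_j^2+\eta_j^2=|\eta_jU-\xi_jU'|^2=|\eta_j\xi-\xi_j\eta|^2+|V_j|^2\leq CQ .
\]
By \eqref{hyp} and the expression for $\Gamma$, the $g_0$-Hessian of $z_j$ is $O(|z_j|)$. Therefore $\Hess\varphi=dz_2^2+dz_3^2+O(\rho^2)$, and $s^2\leq CQ+O(\rho^4)$. The constant in the last term depends on $r$, but that term is at most $\rho^2$ on a small enough neighborhood of the sheet. So $\rho^2+s^2\leq CQ$ there, and Lemma \ref{modelnpc} finishes the proof.
\end{proof}

\subsection{Curvature of the deformed metric}\label{deformed}

The metric $g$ depends on $L$, and the size of the deformation depends on $g$. To avoid a circular choice we need cut-off functions that reach any height within a fixed distance. Put $\ve=c_1/12$.

\begin{lemma}\label{cutoff}
There is $L\geq3$ with the following property. For every $D>0$ there is a smooth function $\chi(r)\geq0$, equal to $0$ for $r\leq2$ and to $D$ for $r\geq L$, such that
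\[
|\chi'|\leq\ve(1+\chi)^{3/2},\qquad|\chi''|\leq\ve(1+\chi)^2 .
\]
\end{lemma}

\begin{proof}
Fix a smooth $\omega:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define $\chi$ by
\[
1+\chi=y^{-2},\qquad y(r)=1-\left(1-(1+D)^{-1/2}\right)\omega\Big(\frac{r-2}{L-2}\Big).
\]
Then $0<y\leq1$, and $|y'|$ and $|y''|$ tend to zero as $L\to\infty$, uniformly in $r$ and $D$. The claim follows from $\chi'=-2y'y^{-3}$ and $\chi''=6y'^2y^{-4}-2y''y^{-3}$.
\end{proof}

Fix this $L$, and then $\ell$, $Z$ and $(W,g)$ as in Section \ref{breaking}. For a constant $D$ still to be chosen, regard $\chi$ as a function near $Z$. Near a collar in $S_i$ we put $r=\operatorname{arcsinh}|z_i|$, and we extend $\chi$ by $0$ near $T$ and by $D$ near the rest of $P$. With $\rho$ the $g$-distance to $Z$, define
\[
\til g=e^{2u}g,\qquad u=\tfrac12\chi\rho^2 .
\]
Near $T\cup\{r<2\}$ this is still the metric $g_0$. Two regions remain.

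\subsubsection{Curvature over the collars}

Suppose $1\leq r\leq L$, so that $g=g_0$. Along the sheet, $|dr|=1$ and the eigenvalues of $\Hess r$ are $0$ and $\tanh r$. Thus, along the sheet,
\[
|d\chi|\leq\ve(1+\chi)^{3/2},\qquad\|\Hess\chi\|\leq2\ve(1+\chi)^2 .
\]
Combining Lemma \ref{deform}, Lemma \ref{margin} and item 3 of Lemma \ref{tilt}, we get
\[
e^{2u}\til K\leq-(c_1+\chi)s^2-(c_1+\chi^2)\rho^2+2\ve(1+\chi)^{3/2}\rho s+2\ve(1+\chi)^2\rho^2+o(\rho^2+s^2).
\]
The two terms containing $\ve$ add up to at most $\ve(1+\chi)s^2+3\ve(1+\chi)^2\rho^2$. Also
\[
c_1+\chi\geq c_1(1+\chi),\qquad c_1+\chi^2\geq\tfrac{c_1}2(1+\chi)^2 .
\]
Since $\ve=c_1/12$, for every value of $D$ we obtain
\begin{equation}\label{incollar}
e^{2u}\til K\leq-\tfrac{c_1}4(\rho^2+s^2)+o(\rho^2+s^2).
\end{equation}

\subsubsection{Curvature away from the collars}

Near $P\setminus\{r<L\}$ we have $\chi=D$. By the properties of $g$ listed in Section \ref{initial}, items 2 and 4 of Lemma \ref{tilt} hold there. Their constant $C$ depends on $g$ and not on $D$. Lemma \ref{deform} gives
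\[
e^{2u}\til K\leq(C-D)s^2+(C+CD-D^2)\rho^2+o(\rho^2+s^2).
\]
We now fix $D$ so large that
\begin{equation}\label{outcollar}
e^{2u}\til K\leq-(\rho^2+s^2)+o(\rho^2+s^2).
\end{equation}

\subsubsection{Proof of Theorem \ref{thmA}}

All constants have been chosen and $Z$ is compact. So we can shrink $W$ until the error terms in \eqref{incollar} and \eqref{outcollar} are less than half of the main terms, and until the remaining part of $W$ lies in the image of $\mathcal U\times\R^2$. By these two estimates and Lemma \ref{modelnpc}, we have $\til K\leq0$ on $W$ and $\til K<0$ on $W\setminus Z$. Together with Proposition \ref{notRF}, this proves the theorem. \qed

\begin{remark}
The normal holonomy of $P$ around a fiber is $-\mathrm{Id}$ in the first two collars and $\mathrm{Id}$ in the other two. So the normal connection cannot be flat, and no product or warped product over $P$ matches the model at all four ends. This is the reason for the deformation. Anderson \cite{Anderson} used strong curvature in the fiber directions to dominate the curvature of a connection over a negatively curved base. Our base has flat planes, and the term $-\chi^2\rho^2$ in Lemma \ref{deform} is what controls the planes close to them.
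\end{remark}

\section{Proof of Theorem \ref{thmB}}\label{closing}

From now on $W$ carries the metric $\til g$. We shrink it so that it retracts onto $Z$.

\subsection{A neighborhood with one concave direction}

\begin{lemma}\label{domain}
There is a compact connected domain $\Omega\subset W$, containing $Z$ in its interior, whose boundary is smooth and has at most one negative principal curvature at each point.
\end{lemma}

\begin{proof}
Let $\rho_T$ and $\rho_Z$ be the distances to $T$ and to $Z$. Fix a small $r_0>0$ and then a much smaller $\tau>0$. Put $F_1=\rho_T-r_0$ and $F_2=\rho_Z-\tau$. Let $\vartheta$ be a smooth convex function with $\vartheta(t)=|t|$ for $|t|\geq\tau/2$, and define
\[
F=\tfrac12\left(F_1+F_2-\vartheta(F_1-F_2)\right),\qquad\Omega=\{F\leq0\}.
\]
Then $F\leq\min(F_1,F_2)\leq F+\tau/4$. So $\Omega$ is a compact neighborhood of $Z$, and we keep only the component that contains $Z$.

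On $\partial\Omega$ both $F_i$ are non-negative, and $F$ depends on $F_i$ only where $F_i\leq\tau$. At such points $F_i$ is, up to a constant, the distance to a totally geodesic submanifold, namely $T$ or a single sheet of $Z\setminus T$. It is therefore smooth and convex. Where both functions are involved their gradients are almost orthogonal, because $\tau\ll r_0$. As $dF$ is a convex combination of $dF_1$ and $dF_2$, it does not vanish on $\partial\Omega$. Finally,
\[
\Hess F\geq-\tfrac12\vartheta''\,(dF_1-dF_2)^2,
\]
and the right-hand side has rank at most one.
\end{proof}

\subsection{Making the boundary convex}

Alexander, Berg and Bishop \cite{ABB} showed that a boundary with one concave direction does not spoil an upper curvature bound in the sense of Alexandrov. The next lemma is a smooth counterpart of that fact.

\begin{lemma}\label{collar}
Let $\Omega$ be a compact domain with smooth boundary $B$ in a Riemannian manifold. Suppose that at each point of $B$ all sectional curvatures are negative and $\II$ has at most one negative eigenvalue. Then the metric of $\Omega$ extends smoothly to $\Omega\cup([0,w]\times B)$, for some $w>0$, so that $K<0$ on the collar and the new boundary is strictly convex.
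\end{lemma}

\begin{proof}
Write the metric just outside $\Omega$ as $dt^2+h_t$. Decompose $\II=\II_+-\II_-$ into its positive and negative parts. The tensor $\II_-$ is continuous and has rank at most one. Given $\delta>0$, choose a smooth tensor $A=\II_-+E$ on $B$ with $\delta h_0\leq E\leq3\delta h_0$.

For $0<t\leq w$ put $q(t)=e^{1-w/t}$, and put $q=0$ for $t\leq0$. Then $0\leq q\leq1$, $q(w)=1$ and $q'\geq q/w$. Consider the metric
\[
dt^2+h_t+2\Big(\int_0^tq\Big)A,\qquad0\leq t\leq w .
\]
Its slices are $O(w)$-close to $h_0$ in $C^2$. Their second fundamental forms are $\II+qA+O(w)$. At $t=w$ this is $\II_++E+O(w)$, which is positive definite for small $w$.

Let $X,Y$ be $h_0$-orthonormal and $U=\cos\theta\,Y+\sin\theta\,\partial_t$. Let $R_0<0$ be the curvature of the corresponding plane at $t=0$. Comparing \eqref{gauss} at $t$ and at $0$ gives
\begin{align*}
R(X,U)\leq{}&R_0-\cos^2\theta\left(\det\nolimits_{X,Y}(\II+qA)-\det\nolimits_{X,Y}\II\right)\\
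&+Cq|\sin\theta|-\frac{\delta q}{w}\sin^2\theta+Cw,
\end{align*}
where $C$ depends on $A$ and not on $w$. The second line is at most $C^2w/4\delta+Cw$.

To estimate the determinants, choose an orthonormal basis $X',Y'$ of the span of $X,Y$ with $X'$ in the kernel of $\II_-$. Adding $q\II_-$ to $\II$ changes the determinant by
\[
q\,\II_+(X',X')\,\II_-(Y',Y')\geq0 .
\]
Adding $qE$ afterwards lowers it by at most $6\delta\|\II\|$. Therefore
\[
R(X,U)\leq R_0+6\delta\|\II\|+C^2w/4\delta+Cw .
\]
By compactness, this is negative if we choose first $\delta$ and then $w$ small enough.
\end{proof}

A strictly convex boundary can be continued to a warped end. This is a standard application of warping in the manner of \cite{BO}; see \cite{CEG} for a related collar construction. We include the proof.

\begin{lemma}\label{funnel}
Let $M$ be compact with strictly convex boundary $B$, and suppose $K<0$ along $B$. After rescaling, its metric extends to $M\cup([0,\infty)\times B)$ so that $K<0$ on the end and the metric is $dt^2+e^{2t}h$ for large $t$, for some metric $h$ on $B$.
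\end{lemma}

\begin{proof}
Extend the metric as $dt^2+h_t$ to a short collar, on which $K<0$ and $\partial_th_t>0$. Reparametrize the family by a non-decreasing function that is the identity near $0$ and is eventually constant. We get a metric $\hat g=dt^2+\hat h_t$ on $[0,\infty)\times B$ with $\partial_t\hat h_t\geq0$ and $\hat h_t$ eventually constant. Its curvature $\hat K$ is bounded, and it is negative near $t=0$.

For large $\kappa$, let $v(t)$ be a smooth convex function with $v=0$ for $t\leq0$ and $v'=\kappa$ for $t\geq\kappa^{-2}$. Passing to $dt^2+e^{2v}\hat h_t$ adds $v'\,\mathrm{Id}$ to the shape operators of the slices, which were non-negative. In orthonormal frames, it multiplies the intrinsic term of \eqref{gauss} by $e^{-2v}$ and the Codazzi term by $e^{-v}$. So on corresponding planes
\[
K\leq\hat K+C(1-e^{-v})-v'^2,
\]
with $C$ independent of $\kappa$. For $t\leq\kappa^{-2}$ we have $v\leq1/\kappa$, and $\hat K$ is bounded above by a negative constant. For $t\geq\kappa^{-2}$ we have $v'=\kappa$. Hence $K<0$ when $\kappa$ is large. Finally, multiply the metric by $\kappa^2$.
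\end{proof}

\subsection{Closing the manifold}

Apply Lemma \ref{collar} to the domain of Lemma \ref{domain}. We get a compact orientable $5$-manifold $M\supset Z$ with $K\leq0$ and strictly convex boundary $B$. It retracts onto $Z$, so $\pi_1(Z)$ embeds in $\pi_1(M)$.

Attach the end given by Lemma \ref{funnel}, and take two copies of the result. For each component of $B$, cut the two corresponding ends at a large level $t_1$ and join them by the manifold of Theorem \ref{ont}. On both sides of each cut the metric is $dt^2+e^{2t}h$, so the glued metric is smooth. Let $N$ be the component of this closed manifold that contains the first copy of $M$.

The manifold $N$ has $K\leq0$. It has rank one, because all sectional curvatures are negative outside the copies of $Z$. As $M$ is locally convex in $N$, we have inclusions
\[
\pi_1(Z)\subset\pi_1(M)\subset\pi_1(N).
\]
Residual finiteness passes to subgroups, so by Proposition \ref{notRF} the group $\pi_1(N)$ is not residually finite. This proves Theorem \ref{thmB} for $n=5$. The cases $n>5$ follow by induction from Theorem \ref{np}, since closed totally geodesic submanifolds are $\pi_1$-injective. \qed

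\begin{proof}[Proof of Corollary \ref{corB1}]
Take a non-trivial element of $\pi_1(N)$ that lies in every subgroup of finite index. Its conjugates have the same property. So, if $\gamma$ is a closed geodesic in its free homotopy class, every lift of $\gamma$ to a finite cover is closed and non-contractible. Every point of the cover is within distance $\operatorname{diam}N$ of such a lift. The injectivity radius at that point is therefore at most $\operatorname{diam}N+\frac12\operatorname{length}\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB2}]
The image of a linear representation of $\pi_1(N)$ is finitely generated, hence residually finite \cite{Malcev}. So the element used in the previous proof is sent to the identity.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{ABB} S. B. Alexander, I. D. Berg and R. L. Bishop. Geometric curvature bounds in Riemannian manifolds with boundary. \textit{Trans. Amer. Math. Soc.} 339 (1993), 703--716.

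\bibitem{Anderson} M. T. Anderson. Metrics of negative curvature on vector bundles. \textit{Proc. Amer. Math. Soc.} 99 (1987), 357--363.

\bibitem{Bel} I. Belegradek. An assortment of negatively curved ends. arXiv:1212.3828.

\bibitem{BO} R. L. Bishop and B. O'Neill. Manifolds of negative curvature. \textit{Trans. Amer. Math. Soc.} 145 (1969), 1--49.

\bibitem{BH} M. R. Bridson and A. Haefliger. \textit{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{BM} M. Burger and S. Mozes. Lattices in product of trees. \textit{Publ. Math. IH\'ES} 92 (2000), 151--194.

\bibitem{Buser} P. Buser. \textit{Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.

\bibitem{CP} F. Carneiro and E. Pujals. Partially hyperbolic geodesic flows. \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014), 985--1014.

\bibitem{CEG} D. Chen, A. Erchenko and A. Gogolev. Riemannian Anosov extension and applications. arXiv:2009.13665.

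\bibitem{DJL} M. Davis, T. Januszkiewicz and J.-F. Lafont. 4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings. \textit{Duke Math. J.} 161 (2012), 1--28.

\bibitem{JPR} Y. de Jesus, L. P. Pi\~neyr\'ua and S. Roma\~na. Partially hyperbolic geodesic flow via conformal deformation. arXiv:2410.21519.

\bibitem{Gromov} M. Gromov. Hyperbolic groups. In \textit{Essays in Group Theory}, Springer, 1987, 75--263.

\bibitem{Hempel} J. Hempel. Residual finiteness for 3-manifolds. In \textit{Combinatorial Group Theory and Topology}, Ann. of Math. Stud. 111, 1987, 379--396.

\bibitem{Hu} B. Hu. Retractions of closed manifolds with nonpositive curvature. In \textit{Geometric Group Theory (Columbus, 1992)}, de Gruyter, 1995, 135--147.

\bibitem{IN} H. Izeki and S. Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. \textit{Geom. Dedicata} 114 (2005), 147--188.

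\bibitem{LR} J.-F. Lafont and L. Ruffoni. Special cubulation of strict hyperbolization. arXiv:2206.03620.

\bibitem{Malcev} A. I. Malcev. On isomorphic matrix representations of infinite groups. \textit{Mat. Sbornik} 8 (1940), 405--422.

\bibitem{Mess} G. Mess. Examples of Poincar\'e duality groups. \textit{Proc. Amer. Math. Soc.} 110 (1990), 1145--1146.

\bibitem{NP} T. T. Nguyen Phan. Nonpositively curved manifolds containing a prescribed nonpositively curved hypersurface. arXiv:1206.0098.

\bibitem{Ontaneda} P. Ontaneda. Riemannian hyperbolization. \textit{Publ. Math. IH\'ES} 131 (2020), 1--72. Long version: Pinched smooth hyperbolization, arXiv:1110.6374.

\bibitem{Wise} D. T. Wise. A non-Hopfian automatic group. \textit{J. Algebra} 180 (1996), 845--847.

\end{thebibliography}

\end{document}
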